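\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Fourier sums for bounded orthonormal systems]{Optimal domain of Fourier sums for bounded orthonormal systems and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S_n$ be the Fourier sums of a uniformly bounded orthonormal system on $(0,1)$. We give the sharp form of Olevskii's theorem that these operators are not uniformly bounded on $L_1$. The largest symmetric space on which they can be uniformly bounded into $L_1$ is $L\sqrt{\log L}$, and the least possible growth of their $L_p$-norms is $\sqrt p$. Both are attained by a complete system. As applications, we extend Bochkarev's divergence theorem from $L_1$ to every Orlicz class of order $o(u\log\log u)$, and we construct a uniformly bounded orthonormal basis of $L\log L$.
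\end{abstract}

\maketitle

\section{Introduction}

Recall that an orthonormal system $\{\varphi_k\}_{k\ge1}$ of real functions on $(0,1)$ is \emph{bounded by} $A$ if $|\varphi_k|\le A$ for all $k$. Necessarily $A\ge1$. Its Fourier sums are
\[
S_nf=\sum_{k\le n}\langle f,\varphi_k\rangle\varphi_k,\qquad f\in L_1 .
\]
Two classical theorems, due to Olevskii \cite{Ol66,Ol75} and Bochkarev \cite{Bo75}, show that the bad behaviour of trigonometric series on $L_1$ is unavoidable:
\begin{quote}
For every uniformly bounded orthonormal system, $\sup_n\|S_n\|_{L_1\to L_1}=\infty$, and the Fourier series of some $f\in L_1$ diverges on a set of positive measure.
\end{quote}

Much more is known for particular systems. Trigonometric sums are governed by the Hilbert transform, and hence by the Calder\'on operator \cite[Ch.~3]{BS}. Walsh sums are modulated Haar martingale transforms, which Astashkin, Huang, Pliev, Sukochev and Zanin \cite{AHPSZ} showed to satisfy the same sharp estimates. In both cases the largest symmetric space mapped uniformly into $L_1$ is $L\log L$, and the $L_p$-norms grow like $p$. Divergent trigonometric series exist in every class $o(u\log\log u)$ \cite{Ko81}. Larger growth is allowed by Konyagin \cite{Kon} and, for Walsh series, by Bochkarev \cite{Bo04}; see \cite{Gab} for recent progress. These constructions use the group structure.

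For general systems, the known quantitative results bound the Lebesgue functions from below by $\log n$ (see \cite{KSz} and \cite[Ch.~9]{KS}). Such bounds say nothing about a fixed space smaller than $L_1$. The functions $\varphi_1,\dots,\varphi_n$ may oscillate on arbitrarily small scales, and then the test functions have uncontrolled height. Devdariani \cite{Dev} recently extended Bochkarev's theorem to certain variable exponent spaces, which are not symmetric. We know of no symmetric space smaller than $L_1$ in which either theorem has been proved for all systems. This leaves the following problem.
\begin{quote}
\begin{center}
\emph{Exactly how far beyond $L_1$ does Olevskii's theorem extend?}
\end{center}
\end{quote}
Our main result answers it, both for arbitrary and for complete systems. Let $\mu(x)$ denote the decreasing rearrangement of $|x|$, and let $\Lambda=L\sqrt{\log L}$ carry the norm
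\[
\|x\|_\Lambda=\int_0^1\mu(t;x)\sqrt{\log(e/t)}\,dt .
\]

\begin{theorem}\label{main}
\textup{(i)} For each $A\ge1$ there is $c_A>0$ such that, for every orthonormal system bounded by $A$ and every $x\in L_1$,
\[
\sup_n\ \sup_{\mu(f)=\mu(x)}\|S_nf\|_1\ge c_A\|x\|_\Lambda .
\]
\textup{(ii)} There are a complete orthonormal system bounded by $10$ and an absolute constant $C$ such that, for all $n$,
\[
\|S_nf\|_1\le C\|f\|_\Lambda\quad\text{and}\quad\|S_n\|_{L_p\to L_p}\le C\sqrt p,\quad 2\le p<\infty .
\]
\end{theorem}

In particular, the trigonometric and Walsh systems are not extremal, even among complete systems.

\begin{corollary}\label{cor}
\textup{(i)} Let $E$ be a symmetric space. There is a uniformly bounded orthonormal system with $\sup_n\|S_n\|_{E\to L_1}<\infty$ if and only if $E\subset L\sqrt{\log L}$. The system may be taken complete.

\textup{(ii)} Let $1<p<\infty$ and $p^*=\max\{p,p/(p-1)\}$. For fixed $A\ge10$, the infimum of $\sup_n\|S_n\|_{L_p\to L_p}$ over the complete orthonormal systems bounded by $A$ is comparable to $\sqrt{p^*}$, with constants independent of $p$.
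\end{corollary}

In Section~\ref{app} we give two applications. The first concerns bases.

\begin{theorem}\label{bases}
If a symmetric space $E$ has a uniformly bounded orthonormal Schauder basis, then both $E$ and its associate space $E'$ are contained in $L\sqrt{\log L}$. In particular, $L\log^\alpha L$ has no such basis for $\alpha<1/2$. On the other hand, there is a uniformly bounded orthonormal system which is a basis of $L\log^\alpha L$ for every $\alpha\ge1$.
\end{theorem}

The second extends Bochkarev's theorem. Here $\phi_E$ is the fundamental function of $E$.

\begin{theorem}\label{div}
Let $E$ be a symmetric space such that
\[
\liminf_{t\to0}\frac{\phi_E(t)}{t\log\log(1/t)}=0 .
\]
For every orthonormal system bounded by $A$ there is $f\in E$ such that $\sup_n|S_nf|=\infty$ on a set of measure at least $A^{-2}$.
\end{theorem}

This applies to every Orlicz space whose Young function is $o(u\log\log u)$. The measure $A^{-2}$ is optimal, since the system may be supported on a set of that measure.

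The two applications leave gaps. We do not decide the range $1/2\le\alpha<1$ in Theorem~\ref{bases}. Nor do we know whether $\log\log$ is optimal in Theorem~\ref{div}. One cannot reach $L\sqrt{\log L}$ there, because Rademacher series of functions in that space converge almost everywhere.

The form of Theorem~\ref{main} follows \cite{AHPSZ}. There a single branch of the dyadic tree is shown to carry the whole Calder\'on operator: the indicator of a short interval is spread into one unit of mass at each dyadic height. Keeping track of rearrangements then identifies the optimal space. A similar count of dyadic scales, with the tree on the set of indices, appears in the proof of Lemma~\ref{coef}. That lemma is a variant of the inequalities of Olevskii and Bochkarev \cite{Ol75,KS}. It gives test functions of controlled height when the Dirichlet kernel is concentrated. When the kernel is diffuse, we use a Gaussian shift instead. The extremal system lives on the shells of one branch. It is built by iterating Olevskii's device of mixing a tall function with Rademacher functions \cite{Ol75}.

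\section{Preliminaries}

\subsection{Decreasing rearrangement}
Let $m$ be Lebesgue measure and put $g^{**}(s)=s^{-1}\int_0^s\mu(t;g)\,dt$. This function decreases in $s$. By \cite[Ch.~2, \S2]{BS},
\begin{equation}\label{HL}
\sup_{\mu(f)=\mu(x)}\langle f,g\rangle=\int_0^1\mu(x)\mu(g),\qquad x\in L_1,\ g\in L_\infty .
\end{equation}

\subsection{Symmetric spaces}
A symmetric space is a nonzero Banach lattice $E$ of measurable functions on $(0,1)$ such that $x\in E$ and $\mu(f)\le\mu(x)$ imply $f\in E$ and $\|f\|_E\le\|x\|_E$. See \cite{BS,KPS}. We have $L_\infty\subset E\subset L_1$. The fundamental function $\phi_E(t)=\|\chi_{(0,t)}\|_E$ increases, and $\phi_E(t)/t$ decreases. Thus $\phi_E(t)\le(1+Ht)\phi_E(1/H)$ for $H\ge1$. Integrating over level sets, we get
\begin{equation}\label{fund}
\|f\|_E\le2H\phi_E(1/H)\qquad\text{if }\|f\|_1\le1,\ \|f\|_\infty\le H .
\end{equation}

\subsection{Dirichlet kernels}
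Fix an orthonormal system with $|\varphi_k|\le A$ everywhere. A \emph{block} is a finite interval $B\subset\mathbb N$. Put $L=|B|$ and
\[
S_Bf=\sum_{k\in B}\langle f,\varphi_k\rangle\varphi_k,\quad V(y)=L^{-1/2}(\varphi_k(y))_{k\in B},\quad\rho(y,z)=V(y)\cdot V(z).
\]
The operator $S_B$ is a difference of two Fourier sums, and its kernel is $L\rho$. Also,
\begin{equation}\label{ker}
|V|\le A,\qquad|\rho|\le A^2,\qquad L\int_0^1\rho(y,z)^2\,dz=|V(y)|^2\le A^2 .
\end{equation}
For a measurable $X\subset(0,1)$ and $\delta>0$, set
\[
\lo_X(B,\delta)=L\iint_{X\times X}\rho^2\chi_{\{|\rho|\le\delta\}},\qquad
\hi_X(B,\delta)=L\iint_{X\times X}\rho^2\chi_{\{|\rho|>\delta\}} .
\]
Then
\begin{equation}\label{sum}
\lo_X(B,\delta)+\hi_X(B,\delta)=\frac1L\sum_{k,l\in B}\Big(\int_X\varphi_k\varphi_l\Big)^2 .
\end{equation}
When $X=(0,1)$ we omit the subscript, and the sum \eqref{sum} equals $1$.

\section{Proof of Theorem \ref{main}}

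\subsection{Lower estimate: the case of a concentrated kernel}

\begin{proposition}\label{conc}
Suppose that $\hi_X(B,\delta)\ge\kappa>0$. Then there are a block $B'\subset B$, a function $h$ with $|h|\le1$, and a set $Y\subset X$ such that
\[
m(Y)\ge\frac{\kappa}{A^4L},\qquad\frac1{m(Y)}\int_Y|S_{B'}h|\ge\frac{\delta\log_2L}{128A^2}.
\]
\end{proposition}

We need two lemmas. For a dyadic interval $J\subset[0,1]$, let $d_J(g)$ be the mean of $g$ over the right half of $J$ minus its mean over the left half.

\begin{lemma}\label{branch}
If $g:[0,1]\to\mathbb R$ is $K$-Lipschitz, then $\sum_Jd_J(g)^2\le16K\|g\|_1$.
\end{lemma}

\begin{proof}
For $s,t\in J$ we have $|g(s)-g(t)|\le\min\{K|J|,\,2\max(|g(s)|,|g(t)|)\}$. Jensen's inequality gives
\[
d_J(g)^2\le2\int_J\min\Big\{K^2|J|,\ \frac{4g(t)^2}{|J|}\Big\}\,dt .
\]
Fix $t$ and sum the integrand along the branch of intervals $J\ni t$. The terms decay geometrically on both sides of the scale $|J|=2|g(t)|/K$, so their sum is at most $8K|g(t)|$. Now integrate in $t$.
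\end{proof}

\begin{lemma}\label{coef}
Let $a_k$, $k\in B$, be real numbers and $\sigma=\sum_{k\in B}|a_k|>0$. Then some block $B'\subset B$ satisfies
\[
\Big\|\sum_{k\in B'}a_k\varphi_k\Big\|_1\ge\frac{\sigma\log_2L}{128AL}.
\]
\end{lemma}

\begin{proof}
Split $[0,1]$ into consecutive intervals $\Delta_k$ of lengths $|a_k|/\sigma$, and put
\[
g_y(t)=\sigma\sum_{k\in B}\sgn(a_k)\,m(\Delta_k\cap[0,t])\,\varphi_k(y).
\]
For fixed $y$, this function of $t$ is $\sigma A$-Lipschitz. For fixed $t$, it is a convex combination of two consecutive partial sums of $\sum_{k\in B}a_k\varphi_k$.

Let $\theta_J$ be the tent function of height one on $J$. Since $d_J(g)=\int g'\theta_J$, orthonormality gives
\[
\int_0^1d_J(g_y)^2\,dy=\sigma^2\sum_{k\in B}\Big(\int_{\Delta_k}\theta_J\Big)^2 .
\]
Let $J$ run over the intervals of length $2^{-j}$, where $2^j\le L$. The numbers $\int_{\Delta_k}\theta_J$ add up to $1/2$, and at most $L+2^j\le2L$ of them are nonzero. By the Cauchy--Schwarz inequality, this generation contributes at least $\sigma^2/(8L)$. There are more than $\log_2L$ such generations. Hence Lemma~\ref{branch} yields
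\[
\frac{\sigma^2\log_2L}{8L}\le16\sigma A\max_t\int_0^1|g_y(t)|\,dy ,
\]
and the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conc}]
There is a point $z$ for which the set $Y=\{y\in X:|\rho(z,y)|>\delta\}$ satisfies $L\int_Y\rho(z,y)^2dy\ge\kappa$. By \eqref{ker}, $m(Y)\ge\kappa/(A^4L)$. Put $f=\sgn\rho(z,\cdot)\,\chi_Y/m(Y)$. Then
\[
A\sum_{k\in B}|\langle f,\varphi_k\rangle|\ge S_Bf(z)\ge\delta L .
\]
Lemma~\ref{coef} gives a block $B'$ with $\|S_{B'}f\|_1\ge\delta\log_2L/(128A^2)$. Take $h=\sgn S_{B'}f$ and use $\langle S_{B'}h,f\rangle=\|S_{B'}f\|_1$.
\end{proof}

\subsection{Lower estimate: the case of a diffuse kernel}
Let $\gamma$ be a standard Gaussian vector in $\mathbb R^B$. For $\tau\ge1$ define
\[
h_\gamma=\sgn(\gamma\cdot V),\qquad f_\gamma=\exp\big(\tau\,\gamma\cdot V-\tfrac12\tau^2|V|^2\big),\qquad H=\exp(3A^2\tau^2).
\]
Note that $h_\gamma$ does not depend on $\tau$.

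\begin{proposition}\label{diff}
If $\tau\ge16A$, $L\ge H^6$ and $\lo(B,1/\tau)\ge1/2$, then
\[
\bE\,(S_Bh_\gamma)^{**}(1/H)\ge\frac{\tau}{8A}.
\]
\end{proposition}

\begin{lemma}\label{gauss}
We have $\bE\|f_\gamma\chi_{\{f_\gamma>H\}}\|_2^2\le1$. For $0\le w\in L_2$,
\[
\bE\langle w,f_\gamma\rangle=\|w\|_1,\qquad\Var\langle w,f_\gamma\rangle\le HL^{-1/2}\|w\|_1\|w\|_2 .
\]
\end{lemma}

\begin{proof}
The first bound follows from $\bE f_\gamma(y)^4\le e^{6A^2\tau^2}=H^2$. Next, $\bE f_\gamma(y)=1$, and the covariance of $f_\gamma(y)$ and $f_\gamma(z)$ is
\[
e^{\tau^2\rho(y,z)}-1\le\tau^2e^{A^2\tau^2}|\rho(y,z)|\le A^{-1}H|\rho(y,z)| .
\]
Finally, $\int|\rho(y,z)|w(z)\,dz\le AL^{-1/2}\|w\|_2$ by \eqref{ker}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{diff}]
Let $\zeta$ be a standard Gaussian variable and $\psi(v)=\bE\sgn(\zeta+v)$. The function $\psi$ is odd and increasing, and $\psi(v)\ge v/2$ on $[0,1]$. Multiplication by the density $f_\gamma(z)$ shifts $\gamma$ by $\tau V(z)$. Hence, for $V(y)\ne0$,
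\[
\bE\,h_\gamma(y)f_\gamma(z)=\psi\big(\tau\rho(y,z)/|V(y)|\big).
\]
The product of this quantity with $\rho(y,z)$ is nonnegative. It is at least $\tau\rho^2/(2A)$ where $|\rho|\le1/\tau$. Writing $g=S_Bh_\gamma$, we obtain
\begin{equation}\label{corr}
\bE\langle g,f_\gamma\rangle\ge\frac{\tau}{2A}\lo(B,1/\tau)\ge\frac{\tau}{4A}.
\end{equation}

Put $M=\|f_\gamma\|_1$. Since $\|g\|_2\le1$,
\[
\langle g,f_\gamma\chi_{\{f_\gamma\le H\}}\rangle\le H\int_0^{\min\{1,M/H\}}\mu(g)\le g^{**}(1/H)+\sqrt{H|M-1|}.
\]
By Lemma~\ref{gauss}, the last term has mean at most $(H^3L^{-1/2})^{1/4}\le1$. The same lemma gives $\bE\langle g,f_\gamma\chi_{\{f_\gamma>H\}}\rangle\le1$. So \eqref{corr} yields $\bE g^{**}(1/H)\ge\tau/(4A)-2\ge\tau/(8A)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}
In this subsection $c$ and $C$ are positive constants depending only on $A$. Write
\[
\mu(x)=\int_{(0,1]}s^{-1}\chi_{(0,s)}\,d\nu(s),
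\]
where $\nu$ is a positive measure of mass $\|x\|_1$. By \eqref{HL} and self-adjointness,
\[
N:=\sup_B\sup_{\mu(f)=\mu(x)}\|S_Bf\|_1=\sup_B\sup_{|h|\le1}\int(S_Bh)^{**}\,d\nu .
\]
It suffices to prove that $\|x\|_\Lambda\le CN$. The choice $B=\{1\}$, $h=\varphi_1/A$ gives
\begin{equation}\label{L1}
N\ge A^{-2}\|x\|_1 .
\end{equation}
Put $\tau_j=16A\,2^j$, $H_j=\exp(3A^2\tau_j^2)$ and $\nu_j=\nu\big((1/H_{j+1},1/H_j]\big)$. Then
\begin{equation}\label{disc}
\|x\|_\Lambda\le C\|x\|_1+C\sum_{j\ge0}\tau_j\nu_j,\qquad\int g^{**}d\nu\ge\sum_{j\ge0}\nu_j\,g^{**}(1/H_j).
\end{equation}

Call $J\ge0$ \emph{diffuse} if some block $B$ satisfies $|B|\ge H_J^6$ and $\lo(B,1/\tau_J)\ge1/2$. The same block then meets the hypotheses of Proposition~\ref{diff} for each $\tau_j$ with $0\le j\le J$. Apply \eqref{disc} to $g=S_Bh_\gamma$, take expectations, and recall that $g^{**}$ decreases. This gives
\begin{equation}\label{first}
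N\ge c\sum_{j\ge0}\nu_j\min\{\tau_j,\tau_J\}.
\end{equation}
If every $J$ is diffuse, we let $J\to\infty$ and are done.

Otherwise, let $J+1$ be the first index that is not diffuse. Then \eqref{first} holds, by \eqref{L1} in the case $J=-1$. Hence $\sum_{j\le J+2}\tau_j\nu_j\le CN$. For $j\ge J+3$, take a block $B$ of length $L=\lceil H_j^{1/2}\rceil$. Since $L\ge H_{J+1}^6$, we have $\hi(B,1/\tau_{J+1})>1/2$. Proposition~\ref{conc} provides $B'$, $h$ and $Y$ with $m(Y)\ge1/(2A^4L)\ge1/H_j$. Therefore
\[
(S_{B'}h)^{**}(1/H_j)\ge c\,\tau_j^2/\tau_{J+1}.
\]
By \eqref{disc}, $\tau_j\nu_j\le CN\tau_{J+1}/\tau_j$. These bounds form a geometric series, and the proof is complete.\qed

\subsection{A family of complete systems}\label{constr}
Let $\{\cF_a\}_{a\ge0}$ be the dyadic filtration and let $r_a$, $a\ge1$, be the Rademacher functions. Suppose we are given a set $\mathbb A\subset\mathbb N$ and sets $Y_a\in\cF_{a-1}$, $a\in\mathbb A$, with
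\[
m(Y_a)=2^{-s(a)-1},
\]
where $s(a)$ takes every value in $\{0,1,2,\dots\}$ infinitely often. Put $Y_a=\emptyset$ for $a\notin\mathbb A$.

For each $a$, form an orthonormal basis of $L_2(\cF_{a-1})$ by normalizing the following functions, in this order: $\chi_{Y_a}$, the Haar functions obtained by successively halving $Y_a$, and the indicators of the atoms outside $Y_a$. The first two kinds are absent if $Y_a=\emptyset$. Multiply these functions by $r_a$ and list them, by increasing $a$, after the constant $1$. This is an orthonormal basis of $L_2$. Its partial sum projections have the form
\[
f\mapsto\bE(f|\cF_{a-1})+r_a\chi_Z\,\bE(r_af|\mathcal A),\qquad Z\in\mathcal A\subset\cF_{a-1},
\]
so their norms on $L_1$ and $L_\infty$ are at most $2$. Each member has constant modulus on its support. We say that it has \emph{level} $s\ge-1$ if the support has measure $2^{-s-1}$.

Call the functions $v_a=m(Y_a)^{-1/2}r_a\chi_{Y_a}$, $a\in\mathbb A$, \emph{reserved}. Let $u_1,u_2,\dots$ be the other members, in their order. For $k=1,2,\dots$ we grow a finite tree with root $u_k$. If $u_k$ has level $\sigma$, the root has rank $\sigma+1$. For a node $w$ of rank $s+1\ge1$, take the first three unused reserved functions $v,v',v''$ of level $s$. The children of $w$ have rank $s$ and are the four functions
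\[
\tfrac12(w\pm v\pm v'\pm v'')\qquad\text{with an even number of minus signs}.
\]
Let $\{\varphi_n\}$ be the nodes of rank zero, listed tree by tree and lexicographically within each tree.

\begin{lemma}\label{mix}
The system $\{\varphi_n\}$ is orthonormal and bounded by $10$. Its linear span contains all dyadic step functions. Moreover,
\[
S_n=Q+R-R'+T ,
\]
where $Q$ has norm at most $2$ on $L_1$ and $L_\infty$, and $R,R'$ are orthogonal projections onto spans of finite sets of reserved functions. The operator $T$ has the form
\begin{equation}\label{T}
Tf=\sum_{v,v'\in\mathcal V}T_{vv'}\langle f,v'\rangle v,\qquad|T_{vv'}|\le2\cdot2^{-|j-j'|}.
\end{equation}
Here $j,j'$ are the levels of $v,v'$, and the finite set $\mathcal V$ consists of one $u_k$ and at most three reserved functions of each level.
\end{lemma}

\begin{proof}
Each branching is an orthogonal change of basis. So the leaves below a node $w$ form an orthonormal basis of the span of $w$ and the reserved functions used below $w$. The levels of the $u_k$ are unbounded, so every reserved function is eventually used. This proves orthonormality and the claim about the span.

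Let $\varphi_n$ belong to the $k$th tree. Let $\mathcal V$ consist of $u_k$ and the reserved functions used along the branch leading to $\varphi_n$. The functions $\varphi_1,\dots,\varphi_{n-1}$ are the leaves of the earlier trees, together with the leaves below the earlier siblings of the nodes on this branch. Thus $S_n$ is the sum of three projections:
\begin{itemize}
\item the projection onto the span of $u_1,\dots,u_{k-1}$, which has the form $Q-R'$;
\item a projection $R$ onto a span of reserved functions;
\item the projection $T$ onto the span of $\varphi_n$ and those siblings.
\end{itemize}

If $u_k$ has level $-1$, then $\varphi_n=u_k$ and the remaining claims are clear. Otherwise $T$ involves at most four nodes of each rank $s$, each in the span of $\mathcal V$. A member of $\mathcal V$ of level $j$ enters such a node with coefficient $\pm2^{s-j-1}$ if $j\ge s$, and does not enter it if $j<s$. Hence
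\[
|T_{vv'}|\le4\sum_{s\le\min\{j,j'\}}2^{2s-j-j'-2}\le2\cdot2^{-|j-j'|},
\]
and $|\varphi_n|\le4\sum_{j\ge0}2^{-j-1}2^{(j+1)/2}\le10$.
\end{proof}

Note that $\|v\|_\infty\|v'\|_1=2^{(j-j')/2}$. So Schur's test gives the following fact.
\begin{equation}\label{schur}
\parbox{0.85\textwidth}{If no point lies in the supports of more than four members of $\mathcal V$, then the operator \eqref{T} is bounded on $L_1$ and $L_\infty$ by an absolute constant.}
\end{equation}

\subsection{Proof of Theorem \ref{main}(ii)}
Let $I_s=(2^{-s-1},2^{-s})$. In Section~\ref{constr} take $\mathbb A=\{2,3,\dots\}$ and $Y_a=I_{s(a)}$, where $s(a)\le a-2$. Then \eqref{schur} applies.

The reserved functions of level $s$ form a normalized Rademacher sequence on $I_s$. For $p\ge2$, Khintchine's inequality gives $\|Rf\|_{L_p(I_s)}\le\sqrt p\,\|f\|_{L_p(I_s)}$. Summing $p$th powers over $s$, we get $\|R\|_{L_p\to L_p}\le\sqrt p$, and likewise for $R'$. Hence $\|S_n\|_{L_p\to L_p}\le C\sqrt p$.

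If $|h|\le1$, the choice $p=2\log(e/t)$ gives
\[
\mu(t;S_nh)\le t^{-1/p}\|S_nh\|_p\le C'\sqrt{\log(e/t)}.
\]
By \eqref{HL}, $\|S_nf\|_1\le C'\|f\|_\Lambda$.\qed

\section{Applications to bases and to divergence}\label{app}

\subsection{Optimal domain and optimal $L_p$-constants}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) If $\sup_n\|S_n\|_{E\to L_1}<\infty$, then Theorem~\ref{main}(i) gives $\|x\|_\Lambda\le C\|x\|_E$. Conversely, an inclusion $E\subset\Lambda$ is continuous by the closed graph theorem, so Theorem~\ref{main}(ii) applies.

(ii) By self-adjointness we may assume that $p\ge2$. The upper bound is Theorem~\ref{main}(ii). For the lower bound, let $q=p/(p-1)$ and $x=\chi_{(0,e^{-p})}$. Then $\|x\|_\Lambda\ge e^{-p}\sqrt p$ and $\|x\|_q=e^{1-p}$. Theorem~\ref{main}(i) gives
\[
\sup_n\|S_n\|_{L_p\to L_p}=\sup_n\|S_n\|_{L_q\to L_q}\ge c_A\sqrt p/e .\qedhere
\]
\end{proof}

\subsection{Bounded orthonormal bases in Zygmund spaces}
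Let $\alpha\ge1$ and $E=L\log^\alpha L$, so that $E'=\exp L_{1/\alpha}$. For $F\in\{E,E'\}$, let $Z_F$ be the Orlicz space on $(0,\infty)$ whose Young function is equivalent to $u^2$ near zero and to that of $F$ near infinity. Up to equivalent norms, $Z_E$ and $Z_{E'}$ are associate to each other. Both are interpolation spaces between $L_1$ and $L_\infty$.

We use the following inequality. If $f_1,\dots,f_n\in F$ are independent with mean zero, and $\bar f_1,\dots,\bar f_n$ are disjointly supported copies of them on $(0,\infty)$, then
\begin{equation}\label{JS}
\Big\|\sum f_i\Big\|_F\le C_F\Big\|\sum\bar f_i\Big\|_{Z_F}.
\end{equation}
For $F=E$ this is due to Johnson and Schechtman \cite{JS}. Astashkin and Sukochev \cite{AS08,AS10} extended it to spaces with the Kruglov property, which include $\exp L_\beta$ for $0<\beta\le1$.

\begin{proof}[Proof of Theorem \ref{bases}]
If $\{\varphi_k\}$ is a basis of a symmetric space, its basis projections are the operators $S_n$. They are uniformly bounded on that space and, being self-adjoint, on its associate. Corollary~\ref{cor}(i) gives the first assertion.

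For the second, take in Section~\ref{constr}
\[
Y_a=\{r_{a-1}=\dots=r_{a-s(a)-1}=1\},
\]
with $\mathbb A$ so sparse that the intervals $[a-s(a)-1,a]\subset\mathbb N$ are disjoint. The reserved functions are then independent and have mean zero.

Let $\mathcal W$ be a finite set of reserved functions, possibly together with one $u_k$. Let $\bar v$, $v\in\mathcal W$, be disjoint copies on $(0,\infty)$, and put
\[
Ug=\sum_{v\in\mathcal W}\langle g,\bar v\rangle v .
\]
Each $\bar v$ has constant modulus on its support. So any partial sum of $\sum\langle g,\bar v\rangle\bar v$ is a contraction on $L_1$ and $L_\infty$. Apply \eqref{JS} to the reserved functions, and treat $u_k$ by the triangle inequality. We find that $U:Z_F\to F$ is bounded for $F=E$ and $F=E'$, uniformly in $\mathcal W$. By duality, $U^*:E\to Z_E$ is uniformly bounded too.

The projections $R$ and $R'$ of Lemma~\ref{mix} have the form $UU^*$. For $\mathcal W=\mathcal V$ we have $T=U\bar TU^*$, where $\bar T$ is given by \eqref{T} with $\bar v,\bar v'$ in place of $v,v'$. By \eqref{schur} and interpolation, $\bar T$ is uniformly bounded on $Z_E$. Hence $\sup_n\|S_n\|_{E\to E}<\infty$. Since dyadic step functions are dense in $E$, the system is a basis.
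\end{proof}

\subsection{Divergent Fourier series}
Theorem~\ref{div} follows from the next statement.

\begin{proposition}\label{ae}
Suppose that $\int_X\varphi_k^2\ge\beta>0$ for all $k$. There is $c>0$ such that, for every sufficiently large $H$, some $f$ with $\|f\|_1\le1$ and $\|f\|_\infty\le H$ satisfies
\[
m\big\{y\in X:\ \sup_B|S_Bf(y)|\ge c\log\log H\big\}\ge c .
\]
\end{proposition}

Put $\kappa=\beta^2/2$. By \eqref{sum}, $\lo_X+\hi_X\ge2\kappa$ for every block. So the hypothesis of one of the following two lemmas holds. Constants in them may depend on the system and on $X$, but not on $H$.

\begin{lemma}
Suppose that for every $\delta>0$ some block satisfies $\lo_X(B,\delta)\ge\kappa$. Then Proposition~\ref{ae} holds, even with $\sqrt{\log H}$ in place of $\log\log H$.
\end{lemma}

\begin{proof}
Write $H=\exp(3A^2\tau^2)$. Choose $\delta\le1/\tau$ with $A^3H\delta\le\kappa^2/32$, and take a corresponding block $B$. Put
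\[
w_y=L\rho(y,\cdot)^2\chi_X\chi_{\{|\rho(y,\cdot)|\le\delta\}},\qquad G_\gamma=S_B(f_\gamma\chi_X).
\]
By \eqref{ker}, $\|w_y\|_1\le A^2$ and $\|w_y\|_2\le A\delta\sqrt L$. Since $\int_X\|w_y\|_1dy\ge\kappa$, the set $X_1=\{y\in X:\|w_y\|_1\ge\kappa/2\}$ has measure at least $\kappa/(2A^2)$.

Fix $y\in X_1$. Lemma~\ref{gauss} gives $\Var\langle w_y,f_\gamma\rangle\le A^3H\delta$. Thus $\langle w_y,f_\gamma\rangle\ge\kappa/4$ with probability at least $1/2$. Now $v(e^v-1)$ is nonnegative, and is at least $v^2/2$ for $|v|\le1$. Hence
\[
G_{\gamma+V(y)}(y)-G_\gamma(y)=L\int_X\rho(y,z)\big(e^{\tau\rho(y,z)}-1\big)f_\gamma(z)\,dz\ge\frac\tau2\langle w_y,f_\gamma\rangle .
\]
So, with probability at least $1/2$, one of the two terms on the left has modulus at least $\kappa\tau/16$. Let $p$ be the probability that $|G_\gamma(y)|\ge\kappa\tau/16$. The density of $\gamma+V(y)$ relative to $\gamma$ has second moment at most $e^{A^2}$. Therefore $1/2\le p+e^{A^2/2}\sqrt p$, and $p\ge e^{-A^2}/16$.

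It follows that
\[
\bE\,m\{y\in X:|G_\gamma(y)|\ge\kappa\tau/16\}\ge c_1:=\frac{\kappa e^{-A^2}}{32A^2}.
\]
By Lemma~\ref{gauss} and Markov's inequality, there is $\gamma$ for which this measure is at least $c_1/2$, while $\|f_\gamma\|_1$ and $\|f_\gamma\chi_{\{f_\gamma>H\}}\|_2$ are at most $8/c_1$. Removing the part where $f_\gamma>H$ changes $G_\gamma$ by at most $8/c_1$ in $L_2$. For large $\tau$, the function $f=\frac{c_1}8f_\gamma\chi_X\chi_{\{f_\gamma\le H\}}$ therefore has the required properties.
\end{proof}

\begin{lemma}
Suppose that there is $\delta>0$ such that $\hi_X(B,\delta)\ge\kappa$ for all blocks. Then Proposition~\ref{ae} holds.
\end{lemma}

\begin{proof}
Put
\[
L=\lfloor\sqrt{\log_2H}\rfloor,\qquad K=L^2,\qquad\lambda=\frac{\delta\log_2L}{256A^2},\qquad\eta=\frac{\kappa}{4A^2}.
\]
Let $B$ be a block of length $L$. Suppose that $X'\subset X$ and $m(X\setminus X')\le\eta$. By \eqref{ker}, $\hi_{X'}(B,\delta)\ge\kappa/2$. Proposition~\ref{conc} gives $B'$, $h$ and $Y\subset X'$ such that the mean of $|S_{B'}h|$ over $Y$ is at least $2\lambda$. Since $|S_{B'}h|\le A\sqrt L$, for large $L$ we have
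\[
m\{y\in Y:|S_{B'}h(y)|\ge\lambda\}\ge\frac{\lambda\,m(Y)}{A\sqrt L}\ge L^{-2}.
\]
Starting from $X'=X$, remove this set and repeat. After at most $K$ steps the removed measure exceeds $\eta$.

Do this for each block $\{rL+1,\dots,rL+L\}$, $r\ge0$. We obtain sub-blocks $B_{r,i}$, functions $|h_{r,i}|\le1$ and sets $X_{r,i}\subset X$, for $1\le i\le K$. For fixed $r$ the sets are disjoint and possibly empty, and
\begin{equation}\label{cover}
|S_{B_{r,i}}h_{r,i}|\ge\lambda\ \text{ on }X_{r,i},\qquad\sum_im(X_{r,i})\ge\eta .
\end{equation}

We combine these functions in a Riesz product. Restrict $r$ to a subsequence along which the following weak limits exist in $L_2$, for $i\le K$ and $1\le k\le L$:
\[
h_{r,i}\to h_i,\qquad\chi_{X_{r,i}}\to p_i,\qquad g_{r,i}\varphi_{rL+k}\to q_{i,k},\quad\text{where }g_{r,i}=\tfrac12(h_{r,i}-h_i).
\]
Then $|g_{r,i}|\le1$, and $g_{r,i}$ and $\varphi_{rL+k}$ tend weakly to zero. Also $\sum p_i\le1$ and $\int\sum p_i\ge\eta$. Put
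\[
F=\prod_{i=1}^K(1+g_{r_i,i}),\qquad0\le F\le2^K\le H .
\]
Let first $r_K\to\infty$, then $r_{K-1}\to\infty$, and so on. In this iterated limit $\int F\to1$, and
\[
m\Big(\bigcup_iX_{r_i,i}\Big)\to\int\Big(1-\prod_i(1-p_i)\Big)\ge\frac\eta2 .
\]

Consider $\langle F,\varphi_{r_iL+k}\rangle$. The limits in $r_j$, $j>i$, delete the corresponding factors of $F$. The limit in $r_i$ then gives $\int q_{i,k}\prod_{j<i}(1+g_{r_j,j})$, and the remaining limits give $\int q_{i,k}$. The quantity $\frac12\langle h_{r_i,i},\varphi_{r_iL+k}\rangle$ has the same limit.

Only finitely many quantities are involved. So we can choose $r_1,\dots,r_K$ in turn such that $\int F\le2$, $m(\bigcup_iX_{r_i,i})\ge\eta/3$, and
\[
\big|\langle F-\tfrac12h_{r_i,i},\varphi_{r_iL+k}\rangle\big|\le\frac1{AL}\qquad\text{for all }i,k .
\]
By \eqref{cover}, $|S_{B_{r_i,i}}F|\ge\lambda/2-1$ on $X_{r_i,i}$. Since $\lambda$ is comparable to $\log\log H$, we may take $f=F/2$.
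\end{proof}

\begin{proof}[Proof of Theorem \ref{div}]
The operators $S_n$ are continuous from the Banach space $E$ into $L_\infty$. By the theorem of Saks \cite{Saks}, there is a measurable set $X$ with two properties:
\begin{itemize}
\item $\sup_n|S_nf|<\infty$ almost everywhere on $X$, for every $f\in E$;
\item $\sup_n|S_nf|=\infty$ almost everywhere off $X$, for some $f\in E$.
\end{itemize}
It remains to show that $m(X)\le1-A^{-2}$.

Suppose not. Then $\int_X\varphi_k^2\ge1-A^2(1-m(X))>0$ for all $k$. Let $c$ be given by Proposition~\ref{ae}. By the first property and Banach's continuity principle \cite{Ban}, there is $M<\infty$ such that
\[
m\{y\in X:\sup_n|S_nf(y)|>M\|f\|_E\}<c\qquad\text{for all }f\in E .
\]
Apply this to the function from Proposition~\ref{ae} and use \eqref{fund}. For all large $H$ we get
\[
c\log\log H\le4MH\phi_E(1/H).
\]
This contradicts the assumption on $\phi_E$.
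\end{proof}

\end{document}
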